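\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\Cbbd{\mathbb{C}}
\def\Rbbd{\mathbb{R}}
\def\Pbbd{\mathbb{P}}
\def\Gcal{\mathcal{G}}
\def\Hcal{\mathcal{H}}
\def\Kcal{\mathcal{K}}
\def\Tcal{\mathcal{T}}
\def\a{\alpha}
\def\d{\delta}
\def\l{\lambda}
\def\eps{\varepsilon}
\def\abs#1{\left|#1\right|}
\def\endproof{\hfill\rule{2mm}{2mm}\medskip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Div}{div}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}
\title[Product formula for Jack polynomials]%
{Dirichlet--Liouville integral on real curves and the product formula for Jack polynomials at $g=5/3$}
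\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $g=5/3$ the Jack polynomials $P_\l^{(1/g)}$ in any number of positive variables satisfy a product formula with a positive measure. The same holds for the Heckman--Opdam and Bessel functions of type $A$. Consequently, for $\beta=10/3$, the $\beta$-sum of any two real spectra and the $\beta$-product of any two positive spectra are probability distributions. The measure is given by an explicit integral over pairs of interlacing plane curves. The main step is an extension of the Dirichlet--Liouville beta integral to real curves of any genus, with a weight built from binary cubic forms. The corresponding conjecture for arbitrary $g>0$ is not settled here.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}
\noindent
The Baxter operator $Q_z$ of the Calogero--Sutherland model was constructed by Kuznetsov, Mangazeev and Sklyanin \cite{KMS}. For $z>1$ its kernel is a probability measure obtained from the Dirichlet--Liouville integral. Its eigenfunctions are the normalised Jack polynomials
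\begin{equation}
\phi_\l(\mathbf x)=\frac{P_\l^{(1/g)}(x_1,\dots,x_n)}{P_\l^{(1/g)}(1,\dots,1)},\qquad g>0,
\end{equation}
and its eigenvalues are $\phi_\l(z,1,\dots,1)$. The eigenvalue problem for $Q_z$ is therefore the case $\mathbf b=(z,1,\dots,1)$ of the \emph{product formula}
\begin{equation}
\phi_\l(\mathbf a)\,\phi_\l(\mathbf b)=\int\phi_\l(\mathbf c)\,\mu_{\mathbf a,\mathbf b}(d\mathbf c),
\label{prod}
\end{equation}
in which $\mu_{\mathbf a,\mathbf b}$ does not depend on $\l$. The rational Calogero model has a similar formula for the Bessel functions,
\begin{equation}
B_{\mathbf s}(\mathbf a)\,B_{\mathbf s}(\mathbf b)=\int B_{\mathbf s}(\mathbf c)\,\nu_{\mathbf a,\mathbf b}(d\mathbf c).
\label{sum}
\end{equation}
In \eqref{prod} the arguments have positive coordinates, and in \eqref{sum} they are real.

Both $\mu_{\mathbf a,\mathbf b}$ and $\nu_{\mathbf a,\mathbf b}$ are known to exist as distributions with compact support. It is a long-standing conjecture that they are probability measures for all $g>0$ and all $n$; see R\"osler \cite{Ros} and Gorin and Marcus \cite[Section 2]{GM}. This is the continuous counterpart of Stanley's positivity conjecture \cite{Stan}. The two distributions serve as the definition of the product and the sum of invariant random matrices with Dyson index $\beta=2g$, so the conjecture asks whether these operations make sense in probability.

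For $g=1/2,1,2$ the answer is yes, since real, complex and quaternionic matrices are available. It is also yes for $n=2$, and whenever all but one of the coordinates of $\mathbf b$ coincide. R\"osler \cite{Ros} proved positivity of \eqref{sum} on radial functions. We know of no published proof for all $n$ at any further value of $g$.

We prove the conjecture for all $n$ at
\begin{equation}
g=5/3,\qquad\text{that is}\qquad\beta=10/3,
\end{equation}
and give a formula for the two measures (Theorem \ref{main}). No symmetric space has this multiplicity. Our argument is tied to this value and does not prove the conjecture for general $g$.

The matrices $A,B$ are replaced by the ternary form $\det(x+yA+zB)$, and the passage to principal submatrices is replaced by the choice of an interlacing form of the next lower degree. Speyer \cite{Spe} used such forms to study Horn's problem, and cones of interlacing forms were studied in \cite{KPV}. We put a positive weight $J(p,q)$ on pairs of interlacing forms. For a fixed $p$, it induces on every line the Dirichlet measure of the operator $Q_0$ from \cite{KMS}. For a fixed $q$, it makes the restrictions of $p$ to two lines independent. The product formula follows from these two properties.

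The weight was suggested by the affine vertex algebra of type $G_2$ at level $-5/3$. Its minimal reduction is trivial \cite{AM,AKMPP}, and it has a realisation by symplectic bosons with values in binary cubics \cite{BMR}. The proofs do not use vertex algebras.

The plan is the following. Section \ref{jack} recalls the integral representation of Jack polynomials. In Section \ref{dirichlet} we define the weight and state the Dirichlet--Liouville integral on a real curve. The differential equation behind it is derived in Section \ref{equation}, and the evaluation is completed in Section \ref{evaluation}. In Section \ref{plane} we apply the integral to each of two interlacing plane curves. The product formula is obtained in Section \ref{product}.

\section{Jack polynomials}\label{jack}
\noindent
Here we recall what is needed about $\phi_\l$ and $B_{\mathbf s}$. Throughout the paper, $c$ stands for positive constants depending only on $g$ and on the degrees and dimensions involved. A differential such as $dP$ denotes the Lebesgue measure on the free coefficients of a polynomial. For a monic polynomial $P$ with roots $\mathbf y$ we put $\Delta(P)=\Delta(\mathbf y)=\prod_{i<j}|y_i-y_j|$.

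Let $P$ have simple real roots $y_1,\dots,y_n$, and let $Q$ be monic of degree $n-1$. The numbers $\xi_i=Q(y_i)/P'(y_i)$ add up to $1$. They are all positive exactly when the roots of $Q$ strictly interlace those of $P$. Let $\pi(P,dQ)$ be the probability measure with density $c\prod\xi_i^{g-1}$ on this simplex:
\begin{equation}
\pi(P,dQ)=c\,\abs{\Res(P,Q)}^{g-1}\Delta(P)^{1-2g}\,dQ.
\label{down}
\end{equation}
Iterating it, we get a probability measure $\pi_{\mathbf y}$ on interlacing arrays $\mathbf y=\mathbf y^{(n)},\mathbf y^{(n-1)},\dots,\mathbf y^{(1)}$. The integral representation of Okounkov and Olshanski \cite{OO}, rederived in \cite[Section 7]{KMS}, and its Bessel limit read
\begin{align}
\phi_\l(\mathbf y)&=\int\prod_{j=1}^n\bigl(y^{(j)}_1\cdots y^{(j)}_j\bigr)^{\l_j-\l_{j+1}}\,d\pi_{\mathbf y},\qquad \l_{n+1}=0,
\label{intjack}\\
B_{\mathbf s}(\mathbf y)&=\int\exp\sum_{j=1}^n(s_j-s_{j+1})\bigl(y^{(j)}_1+\dots+y^{(j)}_j\bigr)\,d\pi_{\mathbf y},\qquad s_{n+1}=0.
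\label{intbessel}
\end{align}
For $\l\in\Cbbd^n$ and positive $\mathbf y$, formula \eqref{intjack} gives the Heckman--Opdam function of type $A$, up to a shift of the spectral parameter \cite{BG,GM}. We allow all such $\l$. Both functions extend continuously to coinciding $y_i$.

Now fix $Q$ with simple real roots $x_1,\dots,x_{n-1}$. The monic polynomials which it strictly interlaces are
\begin{equation}
P(x)=Q(x)\Bigl(x+\a-\sum_{i=1}^{n-1}\frac{\eta_i}{x-x_i}\Bigr),\qquad\a\in\Rbbd,\quad\eta_i>0.
\end{equation}
On this set we use the infinite measure
\begin{equation}
\sigma(Q,dP)=d\a\prod_{i=1}^{n-1}\eta_i^{g-1}d\eta_i=\abs{\Res(P,Q)}^{g-1}\Delta(Q)^{1-2g}\,dP.
\label{up}
\end{equation}
Comparison with \eqref{down} gives the familiar relation (cf.\ \cite{Ner})
\begin{equation}
\Delta(Q)^{2g-1}\,dQ\;\sigma(Q,dP)=c\,\Delta(P)^{2g-1}\,dP\;\pi(P,dQ).
\label{balance}
\end{equation}

\section{Dirichlet--Liouville integral on a real curve}\label{dirichlet}
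\noindent
Let $C$ be a compact Riemann surface of genus $h$, with canonical bundle $K$. Suppose that it has an antiholomorphic involution $x\mapsto\bar x$ whose fixed set $C(\Rbbd)$ cuts it into two halves $C_\pm$. We orient $C(\Rbbd)$ as the boundary of $C_+$, so that a real differential has a sign at each real point. Cauchy's theorem gives the following principle:
\begin{equation}
\text{a holomorphic differential which is $\ge0$ on $C(\Rbbd)$ is zero.}
\label{cauchy}
\end{equation}

Let $D=z_1+\dots+z_r$, $r\ge1$, be a sum of distinct real points. Put
\begin{equation}
U=H^0(K(D)),\qquad d=\dim U=h-1+r.
\end{equation}
Denote by $\Kcal_D$ the open cone of real sections $e$ of $K(2D)$ which are strictly positive on $C(\Rbbd)$. We assume that it is not empty. In a positively oriented real coordinate $t$ at $z_i$ we have
\begin{equation}
e=(e_it^{-2}+\cdots)\,dt,\qquad e_i>0.
\end{equation}
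A nonnegative differential has no simple real poles. So, by \eqref{cauchy}, $e_1+\dots+e_r$ is comparable to a norm on the closure $\overline{\Kcal}_D$.

Let $\Kcal_D^\circ\subset\Kcal_D$ consist of the sections with simple zeroes. It has full measure, since $K(2D)$ has no base points. For $e\in\Kcal_D^\circ$ we write the zeroes as
\begin{equation}
x_1,\dots,x_d\in C_+,\qquad x_{d+a}=\bar x_a.
\end{equation}

Choose a real meromorphic differential $dw$ with no zeroes or poles outside $D$. We identify differentials with functions by dividing by $dw$, and a prime means $d/dw$. The function $E=e/dw$ has at $z_i$ a pole of some order $m_i$, independent of $e\in\Kcal_D$. We also fix a real basis $\varphi_1,\dots,\varphi_d$ of $U$ and a Lebesgue measure $de$.

Let $V=\Sym^3\Cbbd^2$ be the space of binary cubics. It has the symplectic form $\omega$ with $\omega(u^3,v^3)=[u,v]^3$, where $[u,v]=u_1v_2-u_2v_1$. The antilinear map $\tau(u_1,u_2)=(-\bar u_2,\bar u_1)$ acts on $V$, and $\omega(v,\tau v')$ is a positive Hermitian form. For $u\in\Cbbd^2\setminus\{0\}$ put
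\begin{equation}
\Lambda_u=u^2\,\Cbbd^2\subset V.
\end{equation}
This plane is Lagrangian, and its Hermitian orthogonal complement is $\Lambda_{\tau u}$.

Given nonzero vectors $u_1,\dots,u_{2d}$, choose $\tilde u_a$ with $[u_a,\tilde u_a]=1$. Let $\Theta$ be the determinant of the linear map
\begin{equation}
U\otimes V\to\Cbbd^{4d},\qquad
f\mapsto\Bigl(\omega\bigl(f(x_a),u_a^3\bigr),\ \omega\bigl(f(x_a),u_a^2\tilde u_a\bigr)\Bigr)_{a=1}^{2d}.
\label{theta}
\end{equation}
It does not depend on the $\tilde u_a$, and it is homogeneous of degree $4$ in each $u_a$. The kernel of \eqref{theta} is described by the conditions
\begin{equation}
f(x_a)\in\Lambda_a:=\Lambda_{u_a},\qquad a=1,\dots,2d.
\label{cond}
\end{equation}

The symbol $\int d\mathbf u$ will mean the average over independent uniformly distributed unit vectors $u_1,\dots,u_d$, with $u_{d+a}=\tau u_a$. Our weight is
\begin{equation}
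J_D(e)=\prod_{i=1}^re_i^{-2(m_i-1)/3}\;\prod_{a=1}^{2d}\abs{E'(x_a)}^{1/6}\int\abs{\Theta}^{-1/2}\,d\mathbf u .
\label{weight}
\end{equation}
It is finite by Lemma \ref{gram} below.

\begin{theo}\label{DL}
There is a constant $0<C_D<\infty$ such that, for every measurable $F\ge0$,
\begin{equation}
\int_{\Kcal_D}F(e_1,\dots,e_r)\,J_D(e)\,de
=C_D\int_{\Rbbd_+^r}F(\xi_1,\dots,\xi_r)\prod_{i=1}^r\xi_i^{2/3}\,d\xi_i .
\label{DLformula}
\end{equation}
\end{theo}

We also need to know how $C_D$ changes when a real point $z\notin D$ is added. Keep the same $dw$, and use at $z$ the positively oriented coordinate $t$ with $dt=\pm dw$. Choose real differentials $\psi_1\in H^0(K(D+z))$ and $\psi_2\in H^0(K(2z))$ with principal parts $dt/t$ and $dt/t^2$ at $z$. Extend the basis of $U$ by $\psi_1$. On the sections
\begin{equation}
e+\beta\psi_1+\a\psi_2,\qquad e\in H^0(K(2D)),
\label{extend}
\end{equation}
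use the measure $de\,d\a\,d\beta$. The cone $\Kcal_{D+z}$ is not empty, as one sees by taking $\beta=0$ and a small $\a>0$.

\begin{theo}\label{addpoint}
With these normalisations $C_{D+z}=c_0\,C_D$, where $c_0>0$ is an absolute constant.
\end{theo}

The two theorems are proved together in Section \ref{evaluation}. We first establish the properties of $\Theta$.

Call an effective divisor $T$ of degree $d$ a \emph{half} of $e\in\overline{\Kcal}_D\setminus\{0\}$ if $T+\bar T$ is the zero divisor of the section $e$. For every half,
\begin{equation}
H^0(K(D-T))=0.
\label{half}
\end{equation}
Indeed, let $\varphi$ belong to this space and let $\varphi^\dagger$ be the conjugate differential. Then $\varphi\varphi^\dagger/e$ is holomorphic and nonnegative, so it vanishes by \eqref{cauchy}. In particular, $\Det T=\det[\varphi_i(x)]_{x\in T}$ is nonzero for every half of $e\in\Kcal_D^\circ$. Put $T_+=x_1+\dots+x_d$.

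\begin{lemma}\label{gram}
Let $e\in\Kcal_D^\circ$. For unit vectors $u_a$ and $u_{d+a}=\tau u_a$ one has $\abs\Theta\ge c\abs{\Det T_+}^4$. Moreover,
\begin{equation}
\int\abs\Theta^{-1/2}d\mathbf u\le c\,\abs{\Det T_+}^{-6/5}\Bigl(\max_T\abs{\Det T}\Bigr)^{-4/5},
\label{thetabound}
\end{equation}
where $T$ runs over the $2^d$ halves of $e$.
\end{lemma}

{\bf Proof.} Suppose first that $u_a=u$ on a half $T$ and that $u_a$ is proportional to $\tau u$ on $\bar T$. Then \eqref{theta} splits into four scalar maps, and
\begin{equation}
\abs\Theta=c\abs{\Det T}^4.
\label{split}
\end{equation}

Equip $U$ with the positive Hermitian form $(\varphi,\psi)=\oint_{C(\Rbbd)}\varphi\psi^\dagger/e$. Let $L_1,\dots,L_d$ be the basis with $L_a(x_b)=\d_{ab}$ for $a,b\le d$. The residue theorem gives
\begin{equation}
(L_a,L_b)=2\pi i\,\overline{L_b(\bar x_a)}\big/E'(x_a).
\label{lagrange}
\end{equation}
Choose an orthonormal basis $v_{a1},\dots,v_{a4}$ of $V$ whose first two vectors span $\Lambda_a$. In the basis $L_a\otimes v_{aj}$ the map \eqref{theta} is block triangular. The only block whose determinant can vary in modulus with $\mathbf u$ has the entries $L_b(\bar x_a)\,(v_{bj},v_{ai})$, $i,j\le2$. By \eqref{lagrange}, $\abs\Theta$ equals the Gram determinant
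\begin{equation}
\Bigl\|\bigwedge_{a=1}^d(L_a\otimes v_{a1})\wedge(L_a\otimes v_{a2})\Bigr\|^2
\label{wedge}
\end{equation}
times a factor independent of $\mathbf u$.

The distance from $L_a\otimes v_{aj}$ to the span of the preceding vectors is at least the distance from $L_a$ to the span of $L_1,\dots,L_{a-1}$. Equality holds when $u_1=\dots=u_d$. Together with \eqref{split}, this proves the lower bound.

Up to a constant, \eqref{wedge} is the squared norm of a vector polynomial of degree $4$ in each $u_a$. Any nonzero polynomial $R$ of this kind satisfies
\begin{equation}
\int\|R\|^{-2/5}d\mathbf u\le c\,\bigl(\max\|R\|\bigr)^{-2/5}.
\end{equation}
For a scalar polynomial in one vector this follows by factorising $R$ into four linear factors and using H\"older's inequality, since $4\cdot\frac25<2$. The general case follows by taking a component of $R$ and integrating over one vector at a time. Now write $\abs\Theta^{-1/2}=\abs\Theta^{-3/10}\abs\Theta^{-1/5}$ and use \eqref{split} to bound $\max\abs\Theta$ from below. This gives \eqref{thetabound}.
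\endproof

\section{Differential equation for the weight}\label{equation}
\noindent
The measure on the right of \eqref{DLformula} is homogeneous of degree $5/3$ in each variable separately. In this section we lift the corresponding Euler vector fields to the cone.

\begin{prop}\label{euler}
For each $j=1,\dots,r$ there is a smooth complex vector field $\rho_j:\Kcal_D^\circ\to H^0(K(2D))$, bounded on bounded sets, such that
\begin{equation}
\rho_j(e_i)=\d_{ij}\,e_j,\qquad\Div(J_D\,\rho_j)=\tfrac53\,J_D .
\end{equation}
\end{prop}

We fix $j$ and introduce some differentials with values in $\End V$. They exist and are unique because $\Theta\ne0$. Let $S\in H^0(K(D+z_j))\otimes\End V$ satisfy
\begin{equation}
S(x_a)V\subset\Lambda_a\quad\text{for all }a,\qquad (S/e)(z_j)=\tfrac14 .
\end{equation}
For each $a\le2d$, let $\Pi=\Pi^{(a)}\in U\otimes\End V$ satisfy
\begin{equation}
\Pi(x_b)V\subset\Lambda_b\quad\text{for }b\ne a,\qquad(\Pi(x_a)-1)V\subset\Lambda_a .
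\end{equation}
Suppressing the index $a$, we write
\begin{equation}
S_0=S(x_a),\quad S_1=S'(x_a),\quad\Pi_0=\Pi(x_a),\quad\Pi_1=\Pi'(x_a),\quad\kappa=\frac{E''(x_a)}{E'(x_a)}.
\end{equation}
By uniqueness, $\Pi(x)$ annihilates $\Lambda_a$ for every $x$. Hence
\begin{equation}
\Pi_0S_0=\Pi_1S_0=0,\qquad\tr\Pi_0=2 .
\label{kill}
\end{equation}

All these objects are holomorphic in the $2d$ points $x_a$ and the $2d$ vectors $u_a$, considered as independent variables. For $X\in\mathfrak{sl}_2\subset\End V$, let $\partial_X$ be the infinitesimal action of $X$ on the single vector $u_a$. Differentiating the defining conditions and the determinant \eqref{theta}, we get
\begin{align}
\partial_{x_a}S&=-\Pi S_1,&\partial_{x_a}\log\Theta&=\tr\Pi_1,
\label{varx}\\
\partial_XS&=\Pi XS_0,&\partial_X\log\Theta&=-\tr(X\Pi_0).
\label{varu}
\end{align}

Let $Y^*$ be the adjoint of $Y\in\End V$ with respect to $\omega$. Let $\pr$ be the projection of $\End V$ onto $\mathfrak{sl}_2$, orthogonal for the trace form, and put $\langle Y,Y'\rangle=\tr(\pr(Y)Y')$. We write $f\simeq f'$ if $\int(f-f')\abs\Theta^{-1/2}d\mathbf u=0$.

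The proof of the Proposition rests on two lemmas. The first comes from integration by parts in $u_a$, and the second from the residue theorem on $C$.

\begin{lemma}\label{ward}
At every point $x_a$,
\begin{gather}
\tr(\Pi_1^*S_0)+\tfrac12\tr\Pi_1\tr S_0+\tfrac{10}3\langle\Pi_1,S_0\rangle+\tfrac53\langle\Pi_0,S_1\rangle\simeq0,
\label{ward1}\\
\langle\Pi_0,S_0\rangle\simeq-\tfrac25\tr S_0 .
\label{ward2}
\end{gather}
\end{lemma}

{\bf Proof.} Since $\Theta$ has degree $4$ in each $u_a$, the expression
\begin{equation}
\Theta^{-1/2}\bigwedge_{a=1}^{2d}[u_a,du_a]
\label{form}
\end{equation}
defines, up to sign, a holomorphic volume form near the compact cycle $u_{d+a}=\tau u_a$ in $(\Pbbd^1)^{2d}$. On this cycle, conjugation combined with $\tau$ permutes the rows of \eqref{theta} up to signs, so $\Theta$ has constant argument. Thus \eqref{form} is single-valued near the cycle, and it restricts to a constant multiple of $\abs\Theta^{-1/2}d\mathbf u$.

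The Lie derivative of a holomorphic form of top degree along a holomorphic vector field is exact. So for every function $f$ holomorphic near the cycle, Stokes' theorem and \eqref{varu} give
\begin{equation}
\partial_Xf+\tfrac12\tr(X\Pi_0)\,f\simeq0 .
\end{equation}
Let $X_i$ and $X^i$ be dual bases of $\mathfrak{sl}_2$ for the trace form on $V$. Take $X=X_i$ and $f=\tr(X^iS_l)$, and sum over $i$:
\begin{equation}
\tr\Bigl(\sum_iX^i\Pi_lX_i\,S_0\Bigr)+\tfrac12\langle\Pi_0,S_l\rangle\simeq0,\qquad l=0,1 .
\label{ward0}
\end{equation}

The operator $\sum X^iX_i$ on $V$ has trace $3$, so it equals $3/4$. Since $V$ has spin $3/2$, the Casimir operator equals $s(s+1)/5$ in spin $s$. The space $\End V$ is the sum of the spins $0,1,2,3$, and $Y^*=(-1)^sY$ in spin $s$. The map $Y\mapsto\sum X^iYX_i$ acts there by $\frac34-\frac{s(s+1)}{10}$, that is, by $\frac34,\frac{11}{20},\frac3{20},-\frac9{20}$. Therefore
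\begin{equation}
\sum_iX^iYX_i=-\tfrac3{20}\,Y+\tfrac3{10}\,Y^*+\tfrac3{20}\tr Y+\pr(Y).
\label{fierz}
\end{equation}
Substituting this into \eqref{ward0} with $l=1$ and using \eqref{kill}, we obtain $3/10$ times \eqref{ward1}.

For $l=0$ we need $\Pi_0^*$. The differential $\omega(\Pi v,\Pi v')/e$ has no pole other than $x_a$, so its residue there vanishes. Thus $\Pi_0$ is a projection with Lagrangian image and kernel, and $\Pi_0^*=1-\Pi_0$. Now \eqref{ward0} becomes $\frac35\tr S_0+\frac32\langle\Pi_0,S_0\rangle\simeq0$, which is \eqref{ward2}.
\endproof

\begin{lemma}\label{quadratic}
There exists $\Gcal\in H^0(K^2(2D))\otimes\End V$ such that, at every $x_a$,
\begin{equation}
\Gcal(x_a)=E'(x_a)\bigl(\Pi_0-\tfrac12\bigr),\qquad\Gcal'(x_a)=E'(x_a)\bigl(\Pi_1-\Pi_1^*\bigr).
\label{jets}
\end{equation}
\end{lemma}

{\bf Proof.} We use the Cauchy kernel of the problem \eqref{cond}, a tool going back to \cite{KN}. Let $\theta_y(x)$ be a differential of the third kind with residue $1$ at $y$ and $-1$ at $z_1$, chosen locally holomorphically in $y$. Put
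\begin{equation}
G(x,y)=E(y)\Bigl(\theta_y(x)-\sum_{a=1}^{2d}\theta_y(x_a)\,\Pi^{(a)}(x)\Bigr).
\label{kernel}
\end{equation}
For generic $y$, this is the unique differential in $x$ with at most simple poles on $D+y$, with residue $E(y)$ at $y$, and with columns satisfying \eqref{cond}. In particular it does not depend on the choice of $\theta_y$.

The differential $\omega(G(\cdot,y)v,G(\cdot,y')v')/e$ has poles only at $y$ and $y'$. The residue theorem gives
\begin{equation}
G(y,y')=-G(y',y)^* .
\label{symm}
\end{equation}
So $G$ is a meromorphic differential in each variable, with at most simple poles along $D\times C$, $C\times D$ and the diagonal. Its residue on the diagonal is scalar. Let $\Gcal$ be the restriction of its traceless part to the diagonal.

Letting $y\to x_a$ in \eqref{kernel}, we find $G(x,x_a)=E'(x_a)\Pi^{(a)}(x)$. This gives the value of the traceless part at $(x_a,x_a)$ and its derivative in $x$. The derivative in $y$ follows from \eqref{symm}, and we obtain \eqref{jets}.
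\endproof

{\bf Proof of Proposition \ref{euler}.} Put $\rho=\tr S\in H^0(K(D+z_j))$, and let $\rho_j$ be the average of $\rho$ over $\mathbf u$ with weight proportional to $\abs\Theta^{-1/2}$. Clearly $\rho_j(e_i)=\d_{ij}e_j$.

A variation $\dot e$ moves the zero $x_a$ by $-\dot E(x_a)/E'(x_a)$. For fixed $\mathbf u$, the field $\rho$ depends on $e$ only through the factor $e_j$ and the points $x_a$. Hence \eqref{varx} gives
\begin{equation}
\Div\rho=1+\sum_a\frac{\tr(\Pi_0S_1)}{E'(x_a)},\qquad
\rho\bigl(\log\Theta^{-1/2}\bigr)=\sum_a\frac{\tr\Pi_1\tr S_0}{2E'(x_a)},
\end{equation}
where the sums run over all $2d$ zeroes. Also
\begin{equation}
\rho\bigl(\log E'(x_a)\bigr)=\frac{\tr S_1-\kappa\tr S_0}{E'(x_a)} .
\label{logE}
\end{equation}
Both $\Theta$ and $\prod E'(x_a)$ have locally constant argument, so the moduli in \eqref{weight} do not affect logarithmic derivatives. It follows that $J_D^{-1}\Div(J_D\rho_j)$ is the weighted average of
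\begin{equation}
1-\tfrac23(m_j-1)+\sum_a\frac{A_a}{E'(x_a)},
\label{total}
\end{equation}
where
\begin{equation}
A_a=\tr(\Pi_0S_1)+\tfrac12\tr\Pi_1\tr S_0+\tfrac16\bigl(\tr S_1-\kappa\tr S_0\bigr).
\end{equation}

Consider the meromorphic differential
\begin{equation}
\frac{\tr(\Gcal S)-\frac53\langle\Gcal,S\rangle}{e^2}.
\end{equation}
It is regular on $D$, since the numerator has poles of order at most $4$ there. By \eqref{jets} and \eqref{kill}, its residue at $x_a$ is $R_a/E'(x_a)$, where
\begin{multline}
R_a=\tr(\Pi_0S_1)-\tfrac12\tr S_1
-\Bigl(\tr(\Pi_1^*S_0)+\tfrac{10}3\langle\Pi_1,S_0\rangle+\tfrac53\langle\Pi_0,S_1\rangle\Bigr)\\
+\kappa\Bigl(\tfrac12\tr S_0+\tfrac53\langle\Pi_0,S_0\rangle\Bigr).
\end{multline}
Lemma \ref{ward} now shows that
\begin{equation}
R_a\simeq\tr(\Pi_0S_1)-\tfrac12\tr S_1+\tfrac12\tr\Pi_1\tr S_0-\tfrac16\kappa\tr S_0=A_a-\tfrac23\tr S_1 .
\end{equation}
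The residues add up to zero. Consequently
\begin{equation}
\sum_a\frac{A_a}{E'(x_a)}\simeq\frac23\sum_a\res_{x_a}\frac{d\rho}E=-\frac23\sum_i\res_{z_i}\frac{d\rho}E=\frac23\,m_j ,
\end{equation}
because $\rho/E$ takes the value $\d_{ij}$ at $z_i$. So the average of \eqref{total} is $5/3$.

It remains to bound $\rho$. For a unit vector $v\in V$ put $f=Sv$ and $f^\dagger(x)=\tau f(\bar x)$. Both satisfy \eqref{cond}. Hence $\eta=\omega(f,f^\dagger)/e$ belongs to $H^0(K(2z_j))$. It is nonnegative on $C(\Rbbd)$ and has leading coefficient $e_j/16$, so its norm is $O(e_j)$ by \eqref{cauchy}. On $C(\Rbbd)$ we have $\|f\|^2=\eta e$. Thus $f$ stays bounded in the finite-dimensional space to which it belongs, uniformly in $\mathbf u$, when $e$ is bounded.
\endproof

\section{Evaluation of the integral}\label{evaluation}
\noindent
To integrate the equation of Proposition \ref{euler} we must control the weight where zeroes of $e$ collide. Fix a smooth metric on $C$ invariant under conjugation, and for $a,b\le d$ put
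\begin{equation}
\d_a=\dist(x_a,\bar x_a),\qquad\d_{ab}=\dist(x_a,x_b),\qquad\bar\d_{ab}=\dist(x_a,\bar x_b).
\end{equation}
In this section $e$ ranges over a compact subset $\Omega$ of $\overline{\Kcal}_D\setminus\{0\}$. The constants implied by $\lesssim$ and $\asymp$ may depend on $C$, $D$ and $\Omega$. In smooth Hermitian metrics on the relevant line bundles,
\begin{equation}
e_i\asymp\prod_{a=1}^{2d}\dist(x_a,z_i),\qquad\|e'(x_a)\|\asymp\prod_{b\ne a}\dist(x_a,x_b),
\label{sizes}
\end{equation}
where $b$ runs over all the other zeroes.

\begin{lemma}\label{bounds}
On $\Omega\cap\Kcal_D^\circ$ one has
\begin{equation}
J_D(e)\lesssim\prod_a\d_a^{1/3}\prod_{a<b}\d_{ab}^{-14/15}.
\label{pointwise}
\end{equation}
Moreover, for each $i$ and all $\a>0$,
\begin{equation}
\int_{\Omega\cap\{e_i\le\a\}}J_D^{15/14}\,de\lesssim\a^{47/28}.
\label{Lp}
\end{equation}
\end{lemma}

{\bf Proof.} As a section of $K(D)$, the differential $dw$ has order $m_i-1$ at $z_i$. Replace $\abs{E'(x_a)}$ and $\abs\Theta$ in \eqref{weight} by the norms defined by smooth metrics on $K^2(2D)$ and $K(D)$. By \eqref{sizes}, this produces the factors $e_i^{(m_i-1)(1-1/3)}$, which cancel the first product in \eqref{weight}.

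The quotient of $\Det T$ by the Vandermonde determinant is a holomorphic section of a line bundle on $\Sym^dC$. By \eqref{half} it does not vanish on the compact set $\Tcal$ of all halves of all nonzero elements of $\overline{\Kcal}_D$. So $\|\Det T\|$ is comparable to the product of the distances between the points of $T$. Bounding the maximum over $T$ from below by the geometric mean, we get
\begin{gather*}
\|\Det T_+\|\asymp\prod_{a<b}\d_{ab},\qquad
\max_T\|\Det T\|\gtrsim\prod_{a<b}(\d_{ab}\bar\d_{ab})^{1/2},\\
\prod_{a=1}^{2d}\|e'(x_a)\|^{1/6}\asymp\prod_a\d_a^{1/3}\prod_{a<b}(\d_{ab}\bar\d_{ab})^{2/3}.
\end{gather*}
Now \eqref{thetabound} implies \eqref{pointwise}, since $\frac23-\frac65-\frac25=-\frac{14}{15}$ and the exponent of $\bar\d_{ab}$ is positive.

Next consider the map $T\mapsto[T+\bar T]$ from $\Sym^dC$ to the real points of $\mathrm{Pic}^{2d}C$. It is a submersion along $\Tcal$, because $H^0(K(-T))=0$ by \eqref{half}. The set $\Tcal$ is open and closed in a fibre of this map. Indeed, a real section with divisor $T+\bar T$ has constant sign on each real oval. So $\Tcal$ is a compact manifold, fibred by the complete linear systems $|T|$.

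The point $z_i$ is not a base point of $|T|$, because $H^0(K(z_i-T))=0$. By \eqref{sizes}, the condition $e_i\le\a$ confines $T$ to an $O(\a^{1/2})$-neighbourhood of a complex hyperplane in each $|T|$. This part of $\Tcal$ therefore has volume $O(\a)$.

The Jacobian of multiplication of two monic polynomials is their resultant. So the map $T\mapsto T+\bar T$ to real divisors has Jacobian comparable to $\prod_{x,y\in T}\dist(x,\bar y)$. It commutes with the two submersions to the Picard variety, so the same holds for its restriction $\Tcal\to\overline{\Kcal}_D/\Rbbd_+$. The geometric mean of the inverse Jacobians over the $2^d$ halves is comparable to
\begin{equation}
M(e)=\prod_a\d_a^{-1}\prod_{a<b}(\d_{ab}\bar\d_{ab})^{-1}.
\end{equation}
The change of variables formula gives $\int_{\Omega\cap\{e_i\le\a\}}M\,de\lesssim\a$.

Finally, $\prod\d_a\lesssim e_i^{1/2}$ by \eqref{sizes}. So \eqref{pointwise} yields $J_D^{15/14}\lesssim M\prod\d_a^{19/14}\lesssim Me_i^{19/28}$, and \eqref{Lp} follows.
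\endproof

We first prove \eqref{DLformula} for divisors containing enough points in general position, and then remove these points.

\begin{prop}\label{generic}
For almost all $z'_1,\dots,z'_h\in C(\Rbbd)$, Theorem \ref{DL} holds for the divisor $D'=D+z_1'+\dots+z_h'$.
\end{prop}

{\bf Proof.} In this proof all notation refers to $D'$. Let $F$ be smooth with compact support in the open orthant, and let $\Omega$ be the preimage of this support in $\overline{\Kcal}_{D'}$. On $\Omega$ the zeroes stay away from $D'$. The function $N=\prod\abs{E'(x_a)}$ vanishes there exactly outside $\Kcal_{D'}^\circ$. We claim that, for almost all choices of the added points,
\begin{equation}
\int_\Omega\abs{\rho_j(\log N)}\,J_{D'}\,de<\infty .
\label{flux}
\end{equation}

By \eqref{logE}, \eqref{sizes} and the boundedness of $\rho_j$,
\begin{equation}
\abs{\rho_j(\log N)}\lesssim\sum_{a\ne b}\frac1{\dist(x_a,x_b)\prod_{l\ne a}\dist(x_a,x_l)},
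\label{logN}
\end{equation}
with indices running over all $2d$ zeroes. The right-hand sides of \eqref{pointwise} and \eqref{logN} make sense for any divisor $\sum(x_a+\bar x_a)$. In the coordinates $(x_1,\dots,x_d)\in C_+^d$, the smooth volume on real divisors has density comparable to $\prod\d_a\prod_{a<b}(\d_{ab}\bar\d_{ab})^2$. Multiplied by \eqref{pointwise}, it becomes
\begin{equation}
\prod_a\d_a^{4/3}\prod_{a<b}\d_{ab}^{16/15}\,\bar\d_{ab}^{\,2}.
\end{equation}
The product of this with any term of \eqref{logN} is bounded by a constant times a single factor $\d_a^{-2/3}$ or $\d_{ab}^{-14/15}$. These are integrable on $C_+^d$.

By Fubini's theorem, the same majorant is integrable over the real linear system of almost every real line bundle of degree $2d$. The map $(z_1',\dots,z'_h)\mapsto K(2D')$ is a local diffeomorphism to the real Picard variety outside a null set. This proves \eqref{flux}.

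Take a smooth compactly supported function $\chi$ on $\Rbbd$, equal to $1$ near $0$. The function $F\,\chi(\eps\log N)$ has compact support in $\Kcal_{D'}^\circ$. Multiply the equation of Proposition \ref{euler} by it, integrate by parts and let $\eps\to0$. The term containing $\chi'$ is $O(\eps)$ by \eqref{flux}, and $J_{D'}$ is integrable on $\Omega$ by \eqref{Lp}. We get
\begin{equation}
\int\Bigl(e_j\frac{\partial F}{\partial e_j}+\frac53F\Bigr)J_{D'}\,de=0\qquad\text{for all }j .
\end{equation}
Thus the image of $J_{D'}\,de$ in the orthant is a multiple of $\prod e_i^{2/3}de_i$. The multiple is positive because $J_{D'}>0$.
\endproof

\begin{prop}\label{remove}
If Theorem \ref{DL} holds for $D+z$, then it holds for $D$, and $C_{D+z}=c_0C_D$ with an absolute constant $c_0>0$.
\end{prop}

{\bf Proof.} In \eqref{extend} put $\a=\eps^2a$ and $\beta=\eps b$, with $a>0$, and call the resulting section $e_\eps$. Extend the weights by zero outside their cones. Let $e=\gamma\,dt$ at $z$. Near $z$,
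\begin{equation}
e_\eps=\bigl(\eps^2a+\eps bt+(\gamma+o(1))\,t^2\bigr)\frac{dt}{t^2}\qquad\text{as }\eps,t\to0 .
\label{local}
\end{equation}
If $e\notin\overline{\Kcal}_D$ or $b^2>4a\gamma$, then $e_\eps\notin\Kcal_{D+z}$ for small $\eps$.

Suppose that $e\in\Kcal_D^\circ$ and $b^2<4a\gamma$. Then $e_\eps\in\Kcal_{D+z}^\circ$ for small $\eps$. Of its zeroes, $2d$ tend to those of $e$. The other two are $t\sim\eps\zeta$ and $t\sim\eps\bar\zeta$, where $\gamma\zeta^2+b\zeta+a=0$, so that $|\zeta|^2=a/\gamma$. Compared with $J_D(e)$, the three parts of \eqref{weight} acquire asymptotically the factors
\begin{equation}
(\eps^2a)^{-2/3},\qquad\Bigl(\frac{\gamma\sqrt{4a\gamma-b^2}}{\eps a}\Bigr)^{1/3},\qquad c_1\,\frac{\eps^2a}\gamma ,
\end{equation}
with an absolute constant $c_1$. The last factor arises because the only unbounded entries of \eqref{theta} form the $4\times4$ block of $\psi_1\otimes V$ at the two new zeroes. The modulus of its determinant is asymptotic to an absolute constant times $\abs{\eps\zeta}^{-4}$, uniformly in $\mathbf u$. So, almost everywhere,
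\begin{equation}
\eps^{-1/3}J_{D+z}(e_\eps)\longrightarrow c_1\,\gamma^{-2/3}(4a\gamma-b^2)_+^{1/6}\,J_D(e).
\label{limit}
\end{equation}

Let $F(e_1,\dots,e_r)$ and $F_0(a)$ be continuous with compact support in the open orthant and in $(0,\infty)$. On the support of $FF_0\,J_{D+z}(e_\eps)$, the sections $e_\eps$ stay in a compact subset of $\overline{\Kcal}_{D+z}\setminus\{0\}$. In particular $e$ stays bounded. So does $b$, by \eqref{local} at $t=\pm\eps$. Since $d\a\,d\beta=\eps^3da\,db$, estimate \eqref{Lp} gives, on this set,
\begin{equation}
\int\bigl(\eps^{-1/3}J_{D+z}(e_\eps)\bigr)^{15/14}de\,da\,db\lesssim\eps^{-5/14-3+47/14}=1 .
\end{equation}
By uniform integrability we may integrate \eqref{limit} against $FF_0$. The integral of its right-hand side over $b$ is $c_0a^{2/3}J_D(e)$. The integral of its left-hand side is known by hypothesis and does not depend on $\eps$. Cancelling $\int F_0\,a^{2/3}da$, we obtain
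\begin{equation}
C_{D+z}\int F\prod\xi_i^{2/3}d\xi_i=c_0\int F\,J_D\,de .
\end{equation}
This is \eqref{DLformula} with $C_D=C_{D+z}/c_0$.
\endproof

{\bf Proof of Theorems \ref{DL} and \ref{addpoint}.} Add $h$ points to $D$ as in Proposition \ref{generic}, and remove them one at a time by Proposition \ref{remove}. This proves Theorem \ref{DL} for every $D$. Theorem \ref{addpoint} then follows from Proposition \ref{remove}.
\endproof

\section{Interlacing plane curves}\label{plane}
\noindent
From now on $g=5/3$. In this section $x,y,z$ are homogeneous coordinates in the plane, and $o=(1,0,0)$. Let $\Hcal_n$ be the open set of real forms $p(x,y,z)$ of degree $n$ with $p(o)=1$ such that $p(\cdot,y,z)$ has $n$ simple real roots for every real $(y,z)\ne0$. For $q\in\Hcal_{n-1}$ we write $q\prec p$ if the roots of $q(\cdot,y,z)$ always strictly interlace those of $p(\cdot,y,z)$. Discarding null sets, we assume that all complex curves below are smooth and intersect transversally.

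If $q\prec p$, the two curves meet in $d=n(n-1)/2$ pairs of conjugate points. Choose vectors $X_1,\dots,X_{2d}\in\Cbbd^3$ representing these points, with $X_{d+a}$ proportional to $\bar X_a$, so that $\prod_a\ell(X_a)=\Res(p,q,\ell)$ for every linear form $\ell$. Define $j_a$ by
\begin{equation}
\nabla p(X_a)\times\nabla q(X_a)=j_aX_a .
\end{equation}
Let $\Theta$ be the determinant \eqref{theta}, with $U$ replaced by the space of forms of degree $n-2$ in its monomial basis, evaluated at the $X_a$. We put
\begin{equation}
J(p,q)=\prod_{a=1}^{2d}\abs{j_a}^{1/6}\int\abs\Theta^{-1/2}d\mathbf u,\qquad
W(p)=\int_{q\prec p}J(p,q)\,dq,
\label{J}
\end{equation}
and $W=1$ on $\Hcal_1$.

Both $j_a$ and $\Theta$ have degree $2n-4$ in $X_a$. So $J$ does not depend on the choice of the vectors. It is homogeneous in $p$ and in $q$, and a real linear change of coordinates multiplies it by a constant. Put $R_z=\abs{\Res(p,q,z)}$ and $R_y=\abs{\Res(p,q,y)}$. If the points are represented as $(x_a,y_a,1)$ instead, formula \eqref{J} acquires the factor $R_z^{-2(n-2)/3}$, and $\prod\abs{y_a}=R_y/R_z$.

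The point of the construction is that $J(p,q)$ is the weight \eqref{weight} on each of the two curves.

\begin{prop}\label{downplane}
Fix $p\in\Hcal_n$. Then $0<W(p)<\infty$. Under the probability measure $J(p,q)\,dq/W(p)$, the polynomial $Q(x)=q(x,1,0)$ has the distribution $\pi(P,dQ)$, where $P(x)=p(x,1,0)$.
\end{prop}

{\bf Proof.} Let $C$ be the curve $p=0$. The function $y/z$ is real exactly on $C(\Rbbd)$ and is unramified there, so we may take $C_+=\{\Im(y/z)>0\}$. Let $D$ be the section of $C$ by the line $z=0$, and let $dw=dy/p_x$ in the chart $z=1$. Then $m_i=n-1$. The spaces $H^0(K(D))$ and $H^0(K(2D))$ consist of $dw$ times the polynomials of degree at most $n-2$ and $n-1$, respectively.

For $e=q\,dw$ and the local coordinate $t=-1/y$, the coefficients $e_i$ are the numbers $\xi_i$ of Section \ref{jack}. Their sum is $q(o)$. The condition $e\in\Kcal_D$ means that $q/p_x>0$ on $C(\Rbbd)$, which for $q(o)=1$ is the condition $q\prec p$. In the affine chart $\abs{j_a}=\abs{E'(x_a)}$, and $R_z=\Delta(P)^2\prod e_i$. Hence
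\begin{equation}
J(p,q)=\Delta(P)^{-4(n-2)/3}J_D(e).
\end{equation}
Apply Theorem \ref{DL} and restrict, by homogeneity, to the hyperplane $\sum e_i=1$. This gives the statement, together with
\begin{equation}
W(p)=c\,\Delta(P)^{-4(n-2)/3}\,C_D .
\label{WC}
\end{equation}
\endproof

\begin{prop}\label{upplane}
Fix $q\in\Hcal_{n-1}$. Let $Q_1,P_1$ be the restrictions of $q,p$ to $(x,1,0)$, and $Q_2,P_2$ their restrictions to $(x,0,1)$. The image of the measure $J(p,q)\,dp$ on $\{p\succ q\}$ under $p\mapsto(P_1,P_2)$ is
\begin{equation}
c\,W(q)\,\sigma(Q_1,dP_1)\,\sigma(Q_2,dP_2).
\label{independent}
\end{equation}
\end{prop}

{\bf Proof.} Now let $C$ be the curve $q=0$ and $dw=dy/q_x$. Let $D=D_1+D_2$ be the sum of its sections by $z=0$ and $y=0$. Write
\begin{equation}
p=(x+\a_1y+\a_2z)\,q-f,\qquad\deg_xf\le n-2 .
\end{equation}
Then $dp=d\a_1\,d\a_2\,df$. The map $f\mapsto e=f\,dw/y^2$ is an isomorphism onto $H^0(K(2D))$, and $p\succ q$ exactly when $e\in\Kcal_D$. The space $H^0(K(D))$ consists of $dw/y$ times the polynomials of degree at most $n-2$.

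The parameters $\eta_i$ in \eqref{up} are the values of $f/q_x$ at the roots of $Q_1$ and $Q_2$. On $D_1$ we have $m_i=n-2$ and $e_i=\eta_i$. On $D_2$ we have $m_i=2$ and, with the normalisation of Theorem \ref{addpoint}, $e_i=\eta_i/\abs{q_x}$. Writing $\Delta_l=\Delta(Q_l)$, we get
\begin{equation}
R_z=\Delta_1^2\prod_{D_1}e_i,\qquad R_y=\Delta_2^4\prod_{D_2}e_i .
\end{equation}
In the affine chart $\abs{j_a}=\abs{y_a}^2\abs{E'(x_a)}$, and the determinant in \eqref{J} is $\prod y_a^2$ times the one in \eqref{weight}. So the factor which multiplies $\prod\abs{E'(x_a)}^{1/6}\int\abs\Theta^{-1/2}d\mathbf u$ in $J(p,q)$ is $R_z^{-2(n-3)/3}R_y^{-2/3}$. In other words,
\begin{equation}
J(p,q)=\Delta_1^{-4(n-3)/3}\Delta_2^{-8/3}\,J_D(e),
\end{equation}
where $J_D$ is computed in the monomial basis.

We pass to the basis and the measure obtained from those of $D_1$ by adding the points of $D_2$ as in Theorem \ref{addpoint}. The monomials not belonging to $H^0(K(D_1))$ are $x^l/y$, $l\le n-2$. Their matrix of residues on $D_2$ has determinant $\pm\Delta_2^{-1}$, so the change of basis contributes the factor $\Delta_2^2$. Writing $f=f_0(x)+yf_1(x)+y^2f_2(x,y)$, we find that the map from $(f_0,f_1)$ to the principal parts on $D_2$ has determinant $\pm\Delta_2^{-3}\Delta_2^{-1}$. So the change of measure contributes $\Delta_2^4$. Finally,
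\begin{equation}
\prod_{D_2}e_i^{2/3}de_i=\Delta_2^{-10/3}\prod_{D_2}\eta_i^{2/3}d\eta_i .
\end{equation}
The total exponent of $\Delta_2$ is $-\frac83+2+4-\frac{10}3=0$. By Theorems \ref{DL} and \ref{addpoint}, the image measure is
\begin{equation}
c\,\Delta_1^{-4(n-3)/3}\,C_{D_1}\,d\a_1\,d\a_2\prod_{D}\eta_i^{2/3}d\eta_i .
\end{equation}
This equals \eqref{independent}, by \eqref{WC} applied to $q$. For $n=2$ that relation holds trivially.
\endproof

\section{Product formula}\label{product}
\noindent
For $\mathbf a,\mathbf b\in\Rbbd^n$ with distinct coordinates, let $\Hcal_n(\mathbf a,\mathbf b)$ be the set of $p\in\Hcal_n$ with
\begin{equation}
p(x,-1,0)=\prod_{i=1}^n(x-a_i),\qquad p(x,0,-1)=\prod_{i=1}^n(x-b_i).
\end{equation}
The free coefficients are those of the monomials divisible by $yz$. Let $d\hat p$ be the Lebesgue measure on them, and put
\begin{equation}
m_{\mathbf a,\mathbf b}(dp)=\frac{c_n\,W(p)\,d\hat p}{\bigl(\Delta(\mathbf a)\Delta(\mathbf b)\bigr)^{7/3}} .
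\label{m}
\end{equation}
We can now state the main result.

\begin{theo}\label{main}
Let $g=5/3$ and $n\ge1$.

{\rm(a)} For all $\mathbf a,\mathbf b\in\Rbbd^n$ there is a compactly supported probability measure $\nu_{\mathbf a,\mathbf b}$ such that \eqref{sum} holds for all $\mathbf s\in\Cbbd^n$.

{\rm(b)} For all $\mathbf a,\mathbf b\in(0,\infty)^n$ there is a probability measure $\mu_{\mathbf a,\mathbf b}$ with compact support in $(0,\infty)^n$ such that \eqref{prod} holds for all $\l\in\Cbbd^n$, and in particular for all Jack polynomials.

{\rm(c)} For a suitable constant $c_n$ and almost all $\mathbf a,\mathbf b$, formula \eqref{m} defines a probability measure. The measure $\nu_{\mathbf a,\mathbf b}$ is the law of the roots of $p(t,-1,-1)$ under $m_{\mathbf a,\mathbf b}$. The measure $\mu_{\mathbf a,\mathbf b}$ is the law of the roots of $p(0,t,-1)$ under $m_{\mathbf a^{-1},\mathbf b}$, where $\mathbf a^{-1}=(a_1^{-1},\dots,a_n^{-1})$.
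\end{theo}

For the proof we recall some facts about hyperbolic forms \cite{ABG,KPV}. Let $\spec(p;v,v')$ denote the roots of $t\mapsto p(tv-v')$. The vectors $v$ for which $\spec(p;o,v)$ is positive form a convex cone, the hyperbolicity cone of $p$. It is contained in the cone of every $q\prec p$. If $v$ lies in it and the curve is smooth, then $\spec(p;v,v')$ is real and simple for every real $v'$ not proportional to $v$. Consequently the set of interlacing forms, up to positive factors, does not change when $o$ is replaced by $v$.

Starting from $p_n=p$, choose $p_{n-1},\dots,p_1$ successively, with densities $J(p_j,p_{j-1})/W(p_j)$. Denote the law of this chain by $\mathsf P_o^p$. For $v$ in the hyperbolicity cone define $\mathsf P_v^p$ in the same way, using at each step the hyperplane $q(v)=1$ instead of $q(o)=1$, and then rescaling the forms so that $p_j(o)=1$. By the covariance of $J$, Proposition \ref{downplane} applies to every line through $v$. Hence
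\begin{equation}
\text{under $\mathsf P_v^p$, the array $\bigl(\spec(p_j;v,v')\bigr)_{j\le n}$ has the law $\pi_{\spec(p;v,v')}$.}
\label{gibbs}
\end{equation}

Put $v_1=(0,1,0)$ and $v_2=(0,0,1)$.

\begin{prop}\label{twoarrays}
For a suitable $c_n$ and almost all $\mathbf a,\mathbf b$, the measure $m_{\mathbf a,\mathbf b}$ has mass one. If $p$ has this law and the chain is then chosen according to $\mathsf P_o^p$, the arrays $(\spec(p_j;o,v_1))_j$ and $(\spec(p_j;o,v_2))_j$ are independent, with the laws $\pi_{\mathbf a}$ and $\pi_{\mathbf b}$.
\end{prop}

{\bf Proof.} Consider the measure $\mathsf M_n=W(p_n)\,dp_n\,\mathsf P_o^{p_n}$ on chains. It satisfies the recursion
\begin{equation}
\mathsf M_n=\frac{J(p_n,p_{n-1})}{W(p_{n-1})}\,dp_n\;\mathsf M_{n-1},\qquad\mathsf M_1=dp_1 .
\end{equation}
Let $P_1$ and $P_2$ be the monic polynomials with the roots $\mathbf a=\spec(p_n;o,v_1)$ and $\mathbf b=\spec(p_n;o,v_2)$. We claim that the image of $\mathsf M_n$ on the two arrays is
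\begin{equation}
c\,\bigl(\Delta(P_1)^{7/3}\,dP_1\,\pi_{\mathbf a}\bigr)\otimes\bigl(\Delta(P_2)^{7/3}\,dP_2\,\pi_{\mathbf b}\bigr).
\end{equation}
This is clear for $n=1$. By Proposition \ref{upplane}, the passage from $n-1$ to $n$ adds a top row to each array with the kernel $\sigma$, independently of all other data. The factor $W(p_{n-1})$ cancels. Relation \eqref{balance} with $2g-1=7/3$ completes the induction. The Proposition now follows from Fubini's theorem, since $dp_n=dP_1\,dP_2\,d\hat p$.
\endproof

{\bf Proof of Theorem \ref{main}.} We first treat the pairs to which Proposition \ref{twoarrays} applies, and write $\mathsf E$ for the expectation described there.

The sum of the roots $\spec(p_j;o,v)$ is linear in $v$. Therefore the integrand of \eqref{intbessel} for the array in the direction $v_1+v_2$ is the product of the integrands for the directions $v_1$ and $v_2$. By \eqref{gibbs}, its conditional expectation given $p$ is $B_{\mathbf s}(\spec(p;o,v_1+v_2))$. Independence gives
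\begin{equation}
\mathsf E\,B_{\mathbf s}\bigl(\spec(p;o,v_1+v_2)\bigr)=B_{\mathbf s}(\mathbf a)\,B_{\mathbf s}(\mathbf b),
\end{equation}
which is \eqref{sum}.

For \eqref{prod}, let $p$ have the law $m_{\mathbf a^{-1},\mathbf b}$. Then $v_1$ and $v_2$ lie in the hyperbolicity cone, and
\begin{equation}
\spec(p;v_1,o)=\mathbf a,\qquad\spec(p;o,v_2)=\mathbf b .
\end{equation}
The product of the roots $\spec(p_j;v,v')$ is $p_j(v')/p_j(v)$. Put $H(v)=\prod_jp_j(v)^{\l_j-\l_{j+1}}$, so that $H(o)=1$. By \eqref{intjack} and \eqref{gibbs},
\begin{equation}
\phi_\l\bigl(\spec(p;v,v')\bigr)=\int\frac{H(v')}{H(v)}\,d\mathsf P_v^p .
\label{spherical}
\end{equation}

The measure $J(p_j,q)\,dq$ on the cone of interlacing forms is homogeneous of degree $jg$. So replacing $o$ by $v_1$ multiplies the $j$th transition density by $p_{j-1}(v_1)^{-jg}$, divided by the conditional mean of this quantity. By \eqref{gibbs}, this mean depends only on $\spec(p_j;o,v_1)$. Thus the density $L=d\mathsf P_{v_1}^p/d\mathsf P_o^p$ is a function of the first array alone, and so is $H(v_1)$. On the other hand, $H(v_2)$ is a function of the second array. Using \eqref{spherical} and independence, we obtain
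\begin{equation}
\mathsf E\,\phi_\l\bigl(\spec(p;v_1,v_2)\bigr)
=\mathsf E\Bigl[\frac L{H(v_1)}\,H(v_2)\Bigr]
=\mathsf E\Bigl[\frac L{H(v_1)}\Bigr]\,\mathsf E\bigl[H(v_2)\bigr]
=\phi_\l(\mathbf a)\,\phi_\l(\mathbf b).
\end{equation}
This proves (c), and also (a) and (b) for almost all pairs.

By the Helton--Vinnikov theorem \cite{HV,LPR}, every $p\in\Hcal_n$ equals $\det(x+yA+zB)$ for some real symmetric matrices $A$ and $B$. The roots in (c) are then the eigenvalues of $A+B$ and of $A^{-1}B$. Hence, when $\mathbf a$ and $\mathbf b$ range over a compact subset of $\Rbbd^n$ or of $(0,\infty)^n$, the measures just constructed are supported in a fixed compact subset of the same space. Approximate an arbitrary pair by pairs already treated, and take a weakly convergent subsequence of the measures. Since $B_{\mathbf s}$ and $\phi_\l$ are continuous, the limit satisfies \eqref{sum} or \eqref{prod}.
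\endproof

\section{Concluding remarks}\label{discuss}
\noindent
At $g=5/3$, Theorem \ref{main} includes the operators $Q_z$, $z>0$, of \cite{KMS} in a commuting family of positive integral operators with $n$ parameters $\mathbf b$ and eigenvalues $\phi_\l(\mathbf b)$. In particular, every restricted Jack polynomial $\phi_\l(z_1,\dots,z_k,1,\dots,1)$ with positive arguments, which appears in the factorised separation chain, is the eigenvalue of such an operator. The last step of the proof also shows that the measures are supported on the spectra of sums and products of ordinary symmetric matrices with the given eigenvalues.

The value of $g$ is forced by two coincidences. The planes $\Lambda_u$ form a curve of degree $4$ in the Lagrangian Grassmannian, which makes \eqref{form} a volume form. And the identity \eqref{fierz} has exactly the coefficients which turn the divergence into a sum of residues. We have not found a deformation of the weight which keeps both the differential equation and positivity. Positivity for general $g$ therefore remains open. Even at $g=5/3$, our method does not cover arguments on the unit circle, or Stanley's conjecture on the products $P_\l P_\mu$.

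\end{document}
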